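\documentclass[12pt,a4paper]{amsart}
\usepackage{mathtools,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}

\begin{document}
\title{The Deligne--Simpson Problem for $\ell$-adic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

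\begin{abstract}
Given a curve over $\overline\FF_p$ and quasi-unipotent $\ell$-adic representations of the inertia groups at finitely many points, we determine when these are the local monodromies of an irreducible lisse sheaf. There is no restriction on the genus, the rank, the characteristic or the wild ramification.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected projective curve of genus $g$ over $\overline\FF_p$, let $\ell\ne p$ be a prime, and let $I_x$ be the inertia group at $x\in X$. A \emph{datum} of rank $n$ is a family $V=(V_x)$ of continuous quasi-unipotent representations $I_x\to\GL_n(\overline\Q_\ell)$, almost all trivial. (Quasi-unipotence holds for any sheaf defined over a finite field.) The $\ell$-adic Deligne--Simpson problem asks whether $V$ is \emph{realizable}, meaning that some irreducible lisse sheaf on a dense open subset of $X$ has local monodromy $V_x$ at every $x\in X$.

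The problem for the complex projective line has the answer conjectured in \cite{CB2}, by Crawley-Boevey and Shaw \cite{CBS}, Crawley-Boevey and Hubery \cite{CBH}, and Shu \cite{Shu}. For irregular connections see \cite{Hi,JY,KW}. In characteristic $p$ the inertia groups are much larger, and there is no moduli variety of solutions. Rigid sheaves are studied by the algorithm of Katz \cite{Ka3}, as extended by Deligne and Arinkin \cite{Ar}. The globalization theorems of Katz--Gabber \cite{Ka1}, Henniart--Lomel\'\i\ \cite{HL} and Gan--Lomel\'\i\ \cite{GL} allow extra ramification at auxiliary points. Deligne \cite{De} asks for the number of solutions over a finite field, and Yu \cite{Yu} compares it with a count of Higgs bundles in the generic tame case. Here we decide realizability for every datum.

There is one obvious constraint. A character of $I_x$ of order prime to $p$ factors through $\prod_{\ell'\neq p}\Z_{\ell'}(1)$, a group which does not depend on $x$. We say that $V$ satisfies the \emph{determinant condition} if the product of the prime-to-$p$ parts of the characters $\det V_x$ is trivial. In rank one this is equivalent to realizability.

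If $V_x$ has slopes $s_1,\dots,s_n$, its Swan conductor is $\sw(V_x)=\sum s_i$, and we put
\[ a(V_x)=n-\dim V_x^{I_x}+\sw(V_x),\qquad f(V_x)=\sum_i\max(1,s_i). \]
Letting $L$ run through the characters of $I_x$ of finite order, we define
\[ M(V_x)=\min_L\ \min\{2n,\ a(V_x\otimes L),\ f(V_x\otimes L)\}. \]
We call $V$ \emph{minimal} if $\sum_xM(V_x)\ge(2-2g)n$. This is automatic for $g\ge1$. For a tame datum on the line it says that the dimension vector of \cite{CBH}, for a suitable ordering of the eigenvalues, lies in the fundamental region. If $V$ is not minimal and $n\geq2$, then twists and Fourier transforms either show that it is not realizable, or replace it by an equivalent problem of smaller rank (Proposition~\ref{p:reduce}). Thus the question is about minimal data.

The following data $E$ will be called \emph{basic}. For $g=0$ they are the data of rank two with $\sum_xa(\End E_x)=8$, together with the rank one twists of tame data whose dimension vector is the minimal imaginary root of $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$. For $g=1$ they are the data of rank one. For $g\geq2$ there are none. Write $J_k$ for the unipotent representation of $I_x$ with a single Jordan block of size $k$. We say that $V$ is \emph{exceptional} in the following cases.

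(a) $V=E^{\oplus h}$ with $E$ basic, and $E^{\oplus m}$ satisfies the determinant condition for some $1\le m<h$.

(b) $V$ is obtained from $E^{\oplus h}$, where $h\ge2$ and $E$ is basic and satisfies the determinant condition, by the following change at one point $x$. Take an irreducible $W$ whose isotypic part in $E_x$ is a single block $W\otimes J_k$, and replace two copies of this block by $W\otimes(J_{k+1}\oplus J_{k-1})$.

Our main result is the following.

\begin{thm}\label{t:main}
A minimal datum of rank $n\ge2$ is realizable if and only if it satisfies the determinant condition and is not exceptional.
\end{thm}

In particular, for $g\ge2$ the determinant condition is the only obstruction. Existence comes from automorphic forms. Write $V'\preceq V$ if each $V'_x$ is in the closure of the conjugacy class of $V_x$.

\begin{thm}\label{t:weak}
If $V$ is minimal and satisfies the determinant condition, then there is a lisse sheaf, defined over a finite field, whose datum is $\preceq V$.
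\end{thm}

This is proved in sections \ref{s:whit} and \ref{s:poin} with a Poincar\'e series. Such series are the usual tool for globalization \cite{GL,HL}, and it is familiar that a high level suppresses Kloosterman sums \cite{Bl}. The new point is that the local Rankin--Selberg functional equation bounds the support of all the Kloosterman integrals, for any inertial type, and that the bound matches minimality exactly. In section~\ref{s:def} we deform the resulting sheaf, using a dimension count modelled on \cite{CB1}. The irreducible sheaf so obtained is not claimed to be defined over a finite field. Section~\ref{s:exc} rules out the exceptional data, and it is here that we use the main theorem of \cite{CBH}. The proof is completed in section~\ref{s:main}.

\section{Local monodromy and conductors}

We first fix $x$, and write $I=I_x$. A quasi-unipotent representation $V$ of $I$ is a direct sum of blocks $W\otimes J_k$ with $W$ irreducible of finite image. We have $V'\preceq V$ if and only if, for each $W$, the block sizes of $V$ dominate those of $V'$ as partitions of the same integer.

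A \emph{slot} is a pair $i=(W,j)$ with $j\ge1$, and its rank is $d_i=\dim W$. Two slots are \emph{parallel} if their representations differ by a tame character. The \emph{class} of $V$ is the formal sum $\alpha=\sum\alpha_i\,i$, where $\alpha_{(W,j)}$ is the number of blocks $W\otimes J_k$ with $k\ge j$. For $i=(W,j)$ and $i'=(W',j')$ put
\[ B(i,i')=d_id_{i'}+\sw(W^\vee\otimes W')-\mathbf 1_{[i=i']}. \]
Extending bilinearly, we get $a(V^\vee\otimes V')=B(\alpha,\alpha')$.

For $s>0$ write $i\sim_si'$ if $W$ and $W'$ have a common constituent on the ramification group $I^s$, and put $e_s(i)=d_i^2/\dim\End_{I^s}W$. By Clifford theory this is an equivalence relation, $e_s$ is constant on its classes, and $\dim\Hom_{I^s}(W,W')=d_id_{i'}/e_s(i)$ when $i\sim_si'$. For $-1<s\le0$ let $\sim_s$ be equality and $e_s(i)=d_i^2$. The relations become coarser as $s$ increases, and
\begin{equation}\label{e:tree}
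B(i,i')=d_id_{i'}\int_{-1}^\infty\Bigl(1-\frac{\mathbf 1_{[i\sim_si']}}{e_s(i)}\Bigr)ds.
\end{equation}

\begin{lem}\label{l:max}
Let $u\ne0$ be a rational combination of slots, of rank zero. Then $B(u,u)<0$, and there is a slot $i$ with $u_i<0$ and $B(u,i)>0$.
\end{lem}

\begin{proof}
Give the slot $i$ mass $u_id_i$, and write $u(C)$ for the mass of a class $C$ for $\sim_s$. If $C_s(i)$ is the class of $i$, then
\[ B(u,u)=-\int\sum_C\frac{u(C)^2}{e_s(C)}\,ds,\qquad B(u,i)=-d_i\int\frac{u(C_s(i))}{e_s(i)}\,ds. \]
The first assertion follows. Only finitely many partitions of the support of $u$ occur. In the coarsest one having a class of non-zero mass, choose a class of negative mass. In the next choose a subclass of negative mass, and so on. This ends at a suitable slot.
\end{proof}

\begin{lem}\label{l:BH}
Let $W$ be irreducible of dimension $d\ge2$, with slope $\sigma$ least among its twists by characters. Then the denominator $e$ of $\sigma$ is at least $2$, and $\sw(\End W)\ge d^2\sigma(1-1/e)$.
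\end{lem}

\begin{proof}
Extend $W$ to the Weil group of a local field $F$ with finite residue field. The proof of the lemma in \cite[\S2.3]{BH} gives $\sw(\End W)\ge d^2\sigma(1-1/[F':F])$, where $F'\ne F$ is generated by a minimal element of valuation $-\sigma$. Since $W$ is irreducible on inertia, it has no unramified self-twists, so $F'/F$ is totally ramified. Thus $[F':F]=e$.
\end{proof}

Part (i) of the next lemma is the analogue of estimates for connections in \cite[\S4]{Ar}.

\begin{lem}\label{l:excess}
Let $V$ have rank $n$ and class $\alpha$, and put $M=M(V)$ and $\epsilon(i)=B(\alpha,i)-d_iM$.

(i) For every slot $i$, the integer $\epsilon(i)$ is non-negative.

(ii) If $i=(L,j)$ has rank one, then $\alpha_i+\epsilon(i)\ge n(i)$, where $n(i)$ is the sum of $\min(1,s)$ over the slopes $s$ of $V\otimes L^{-1}$.

(iii) Suppose $d_i\ge2$ and $\alpha_i>0$. If $\epsilon(i)=0$, or if $\epsilon(i)=1$ and $d_i<n$, then $d_i=2$ and $B(i,i)=4M/n\in\{4,6,8\}$. In the first case $\alpha=(n/2)i$. In the second case $\alpha=ki+i'$, where $i'\neq i$ is either parallel to $i$, or has rank one and $\epsilon(i')=k-1$.
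\end{lem}

\begin{proof}
If $i=(L,j)$ has rank one, then $B(\alpha,i)=n+\sw(V\otimes L^{-1})-\alpha_i$. This is at least $a(V\otimes L^{-1})$, and equals $f(V\otimes L^{-1})+n(i)-\alpha_i$, giving (i) and (ii).

Now let $i=(W,j)$ with $d=d_i\ge2$, and twist so that Lemma~\ref{l:BH} applies, with $\sigma=c/e$. Put $\kappa(s)=\max(1,s)$ if $\sigma<2$, and $\kappa(s)=2$ if $\sigma>2$. For a slot $i'$ of rank $d'$ and slope $s'$, consider the integer $b(i')=B(i,i')-dd'\kappa(s')$. Then
\[ \epsilon(i)=\sum_{i'}\alpha_{i'}b(i')+d(M'-M), \]
where $M'\ge M$ is $f(V)$ or $2n$. Since $e$ divides $d$, we have
\[ \frac{B(i,i)}{d^2}\ge1-\frac1{d^2}+\sigma\Bigl(1-\frac1e\Bigr)\ge1+\frac{c(e-1)-1}{e^2}\ge\kappa(\sigma). \]
One checks the last inequality separately for $c<e$, for $e<c<2e$ and for $c>2e$. Equality throughout requires $d=e=2$ and $c\in\{1,3,5\}$. Thus $b(i)\ge0$.

If $i'\ne i$ and $s'=\sigma$, then \eqref{e:tree} gives $b(i')\ge(d'/d)(b(i)+1)$, with equality only if $W$ and $W'$ have a common constituent on wild inertia. If $d=d'$ this makes the slots parallel. If $s'\ne\sigma$, then $B(i,i')=dd'(1+\max(\sigma,s'))$, so $b(i')\ge d'\min(d,d\sigma)\ge1$. Here $b(i')=1$ only if $d'=1$, $d\sigma=1$ and $s'=0$.

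This proves (i) and the first case of (iii). In the second case $\alpha$ has at least two terms, counted with multiplicity, so $b(i)=0$. Then $M'=M$, and there is just one further slot $i'$, with $\alpha_{i'}=b(i')=1$. If $s'=\sigma$, then $d'$ is even, so $d'=2$ and $i'$ is parallel to $i$. Otherwise $M=n=2k+1$ and $B(\alpha,i')=3k$.
\end{proof}

We return to the curve. Fix a non-empty finite set $S\subset X$ outside which the data in question are trivial, and put $X^\circ=X\setminus S$. Their classes lie in the lattice of families $\beta=(\beta_x)_{x\in S}$ of combinations of slots, all of the same rank. We define
\[ \Delta(\beta,\beta')=(2g-2)\rank\beta\,\rank\beta'+\sum_{x\in S}B(\beta_x,\beta'_x),\qquad \pp(\beta)=1+\tfrac12\Delta(\beta,\beta). \]
For lisse sheaves $\F,\F'$ on $X^\circ$ with classes $\beta,\beta'$, the Grothendieck--Ogg--Shafarevich formula and duality give
\begin{equation}\label{e:GOS}
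\dim H^1_!(\F^\vee\otimes\F')=\Delta(\beta,\beta')+\dim\Hom(\F,\F')+\dim\Hom(\F',\F).
\end{equation}
Here $H^1_!$ is the image of $H^1_c(X^\circ,-)$ in $H^1(X^\circ,-)$. The space $H^1_!(\End\F)$ is symplectic, so $\pp(\beta)$ is an integer, and it is non-negative if $\F$ is irreducible. If $V$ has rank $n$ and class $\alpha$, then
\begin{equation}\label{e:nef}
\Delta(\alpha,\beta)=\rank\beta\,\Bigl(\sum_xM(V_x)+(2g-2)n\Bigr)+\sum_{x,i}\beta_{x,i}\,\epsilon_x(i).
\end{equation}
For $V$ minimal and $\beta$ with non-negative coefficients, all the terms here are non-negative.

\begin{lem}\label{l:hodge}
If $\beta,\beta'$ have positive rank and $\Delta(\beta,\beta),\Delta(\beta',\beta')\ge0$, then $\Delta(\beta,\beta')\ge\sqrt{\Delta(\beta,\beta)\Delta(\beta',\beta')}$, with equality only if they are proportional.
\end{lem}

\begin{proof}
Rescale to rank one, and apply Lemma~\ref{l:max} to $\beta-\beta'$.
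\end{proof}

\begin{lem}\label{l:rankone}
A datum of rank one is realizable if and only if it satisfies the determinant condition. Hence every realizable datum satisfies this condition.
\end{lem}

\begin{proof}
Use the exact sequence $H^1(X^\circ,\Q/\Z)\to\bigoplus_SH^1(I_x,\Q/\Z)\to H^2_c(X^\circ,\Q/\Z)$, whose last term is $\bigoplus_{\ell'\ne p}\Q_{\ell'}/\Z_{\ell'}(-1)$. Necessity also holds for a sheaf of infinite order, by the same sequence with finite coefficients.
\end{proof}

\section{The Fourier transform}

In this section $g=0$. Choose a point $\infty$. If $\F$ is irreducible of rank $n\ge2$ with datum $V$, the Fourier transform of its middle extension is the middle extension of an irreducible sheaf, of rank
\begin{equation}\label{e:FT}
\sum_{x\ne\infty}a(V_x)+f(V_\infty)-n.
\end{equation}
Let $V'$ be its datum. By stationary phase \cite{Lau}, \cite[Chapter 7]{Ka2}, the local Fourier transforms compute from $V$ the representation $V'_\infty$ and the quotients $V'_y/(V'_y)^{I_y}$ for $y\ne\infty$. One recovers $V'_y$ by lengthening each unipotent block of the quotient by one and adding trivial summands.

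This recipe can be applied to any datum of rank $n\ge2$. It fails if \eqref{e:FT} is not positive, or is too small to hold the lengthened blocks, and then $V$ is not realizable. Otherwise it produces a datum $V'$. The local transforms are equivalences, so the inverse recipe leads from $V'$ back to $V$. Thus $V$ is realizable if and only if $V'$ is.

The following is the reduction step of \cite{Ka3,Ar}, in the form that we need.

\begin{prop}\label{p:reduce}
Let $V$ be a non-minimal datum of rank $n\ge2$. A twist followed by a Fourier transform, performed at most twice, either shows that $V$ is not realizable, or gives a datum of rank $\sum_xM(V_x)-n<n$ which is realizable if and only if $V$ is.
\end{prop}

\begin{proof}
Choose characters $L_x$ attaining $M(V_x)$, trivial where $V_x$ is trivial. As $f\ge n$ and $\sum M(V_x)<2n$, we have $M(V_x)=a(V_x\otimes L_x)$ with at most one exception. If there is an exception, call it $\infty$. Changing $L_\infty$ by a tame character does not affect $f$, so we may assume that $(L_x)$ is realizable. Now twist by it and use \eqref{e:FT}.

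Suppose there is no exception. If $(L_x)$ is realizable, then \eqref{e:GOS} shows that any sheaf with datum $V$ has a subsheaf or quotient of rank one, so $V$ is not realizable. If not, choose $\infty\notin S$, and a tame character $L_\infty\ne1$ making $(L_x)$ realizable. Twist and transform. If the recipe succeeds, the new datum has rank $n'=\sum M(V_x)$, has slopes at most $1$ at $\infty$, and has only one other singular point, where it is $\chi^{\oplus n}\oplus1^{\oplus(n'-n)}$ with $\chi\ne1$ tame. Twist by the Kummer sheaf which cancels $\chi$, and transform again. The rank becomes $n'-n$.
\end{proof}

\section{Whittaker functions}\label{s:whit}

Fix an isomorphism $\overline\Q_\ell\cong\C$. Let $F$ be a local field of characteristic $p$, with valuation $v$, ring of integers $\OO$, maximal ideal $\mathfrak p$ and residue field $\FF_q$. Let $V$ be a quasi-unipotent representation of its inertia group, of rank $n\ge2$ and class $\alpha$. We assume that each constituent $W$ of $V$ extends to the Weil group, which is true after enlarging $q$. We use the local Langlands correspondence, and its compatibility with $\gamma$-factors of pairs \cite{LRS}.

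Let $G=\GL_n(F)$, and let $U$ be the upper unitriangular subgroup. Let $\psi$ be an additive character, with $\mathfrak p^{-\nu}$ the largest fractional ideal in its kernel, and put $\psi(u)=\psi(\sum u_{k,k+1})$ for $u\in U$. Let $\mathcal G=C_c^\infty(U\backslash G,\psi)$. Given $\varphi\in\mathcal G$, $1\le r<n$ and $z\in F^\times$, we define a function on $\GL_r(F)$ by
\[ \Phi_{r,z}(h)=\int\varphi\left(\begin{pmatrix}0&z1_{n-r}\\h&0\end{pmatrix}u(Y)\right)\psi(-Y_{r1})\,dY,\qquad u(Y)=\begin{pmatrix}1_r&Y\\0&1_{n-r}\end{pmatrix}, \]
where $Y$ runs through the $r\times(n-r)$ matrices. If $\varphi$ is supported on $v(\det)=0$, then $v(\det h)$ is constant on the support of the integrand. Looking at the last $r$ rows, we see that this support is compact modulo the unitriangular group $U_r$.

Let $\omega$ be the character of $\OO^\times$ corresponding to $\det V$. If $(r/n)\alpha$ is integral, it is the class of a representation, and we define $\omega_r$ from this in the same way.

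\begin{prop}\label{p:local}
There is a function $\varphi\in\mathcal G$, supported on $v(\det)=0$, with the following properties.

(i) $\varphi(z)=\omega(z)$ for $z\in\OO^\times$.

(ii) If $\pi$ is irreducible and generic, and some homomorphism $\mathcal G\to\pi$ is non-zero on $\varphi$, then the parameter of $\pi$ restricted to inertia is $\preceq V$.

(iii) If $\Phi_{r,z}\ne0$, then $-v(z)\ge r(\nu+M(V)/n)$. If moreover equality holds, then $(r/n)\alpha$ is integral and $\Phi_{r,z}(\varepsilon h)=\omega_r(\varepsilon)\Phi_{r,z}(h)$ for $\varepsilon\in\OO^\times$.
\end{prop}

The proof occupies the rest of the section. Let $m_W$ be the multiplicity of $W$ in $V$, and let $\sigma_W$ be a unitary supercuspidal representation corresponding to an extension of $W$. It has no unramified self-twists. Let $\mathfrak s$ be the Bernstein component whose cuspidal supports consist of twists $\sigma_W\otimes t_l^{v(\det)}$, $1\le l\le m_W$, for each $W$. Its centre $A$ is the tensor product over $W$ of the rings of symmetric Laurent polynomials in the $t_l$. Let $\mu$ be the Plancherel measure \cite{Wa} on the tempered representations in $\mathfrak s$.

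For each $W$, divide $\{1,\dots,m_W\}$ into consecutive intervals of lengths $\alpha_{(W,1)},\alpha_{(W,2)},\dots$, and put
\[ H_W=\prod_{l<l'}(1-t_l/t_{l'})\prod_{\substack{l<l'\text{ in}\\\text{different intervals}}}(1-qt_l/t_{l'})^{-1}. \]
We write $\CT$ for the constant term, expanding in powers of $t_l/t_{l'}$ for $l<l'$. Expressing Plancherel measure by such a shifted contour goes back to Heckman and Opdam \cite{HO}.

\begin{lem}\label{l:D}
There is an element $D\in A$, homogeneous of degree zero, such that $\int aD\,d\mu=\CT(a\prod_WH_W)$ for all $a\in A$, and such that any irreducible generic $\pi\in\mathfrak s$ with $D(\pi)\ne0$ has inertial parameter $\preceq V$.
\end{lem}

\begin{proof}
Up to a constant, $\mu$ is the product over $W$ of the Plancherel measures for the Iwahori components of the groups $\GL_{m_W}(F)$, see \cite{AP,BHK}. We may therefore work with one $W$, and write $m=m_W$. Put
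\[ K_c=\prod_{l<l'}\frac{1-t_l/t_{l'}}{1-ct_l/t_{l'}},\qquad C_c=\prod_{l<l'}\frac{1-ct_{l'}/t_l}{1-t_{l'}/t_l}. \]

A tempered representation in the Iwahori component is generic, so contains the sign character of the finite Hecke algebra exactly once. Thus $\int a\,d\mu$ is proportional to the canonical trace of $ae_{\mathrm{sgn}}$ in the affine Hecke algebra. For the trivial idempotent, Macdonald's formula \cite{Mac} says that $\tr(ae_{\mathrm{triv}})=\tr(e_{\mathrm{triv}})\CT(aK_{1/q})$, and this is an identity of rational functions of $q$. The isomorphism $T_s\mapsto-qT_s$ between the Hecke algebras with parameters $q$ and $1/q$ preserves the trace, fixes central elements of degree zero, and takes $e_{\mathrm{sgn}}$ to $e_{\mathrm{triv}}$. Elements of non-zero degree have trace zero. Hence $\int a\,d\mu$ is a non-zero constant times $\CT(aK_q)$.

Let $Q_c$ be the product of $1-ct_l/t_{l'}$ over the pairs $l<l'$ in the same interval, so that $Q_qK_q=H_W$. Define the Laurent polynomial $D_c=\sum_{w\in S_m}w(Q_cC_c)$. The function $K_c/C_c$ is symmetric, and $\sum_ww(C_c)=\prod_{k=1}^m(1-c^k)/(1-c)$. For $|c|<1$, symmetrizing the integrals over the unit torus gives
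\[ \CT(aD_cK_c)=\CT(aQ_cK_c)\prod_{k=1}^m\frac{1-c^k}{1-c}. \]
Both sides are polynomial in $c$, so this holds for $c=q$. We take $D$ to be the appropriate multiple of $D_q$.

The cuspidal support of $\pi$ is a union of strings $(t,qt,\dots,q^{\lambda-1}t)$, whose lengths are the block sizes of its parameter. If $D(\pi)\ne0$, then $D$ stays non-zero when the strings are moved into general position. So $Q_qC_q\ne0$ for some ordering of these $m$ points. As $C_q\ne0$, each string appears in increasing order. As $Q_q\ne0$, consecutive members of a string lie in different intervals. Thus each string meets each interval at most once. This gives a $0$--$1$ matrix whose row sums are the string lengths and whose column sums are the $\alpha_{(W,j)}$, and the required dominance follows.
\end{proof}

\begin{lem}\label{l:res}
Write $m=m_W$ and $m_j=\alpha_{(W,j)}$. Let $0\le\rho<m$, $N\in\Z$ and $b_1,\dots,b_\rho\in\C$. Suppose that
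\[ \CT\Bigl(H_W\prod_{l=1}^m\Bigl(t_l^N\prod_{k=1}^\rho\frac{t_l-qb_k}{t_l-b_k}\Bigr)\Bigr)\ne0, \]
the fractions being expanded at $t_l=\infty$. Then $N\le m_1\rho/m$, and if equality holds, then every $m_j\rho/m$ is an integer.
\end{lem}

\begin{proof}
The constant term is a polynomial in the $b_k$, so we may take them generic. It is an integral against $\prod dt_l/t_l$ over circles with $|b_k|<|t_1|$ and $q|t_l|<|t_{l+1}|$. We shrink $t_1,t_2,\dots$ in turn to very small circles, still satisfying the second set of inequalities.

Suppose that we pick up the residue at $t_l=b_k$. For a later variable $t$ in a different interval, the factors involving $b_k$ then multiply to $1$. For a later variable in the same interval they multiply to $(t-qb_k)/t$. For an earlier variable the new factor is holomorphic at $0$. Thus the only poles ever crossed are the $b_k$, and each is used at most once.

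Consider a non-zero term in the resulting sum, in which $r_j$ variables from the $j$th interval have been placed at the $b_k$. Put $R=\sum r_j\le\rho$. Each remaining variable in that interval occurs with exponent at least $N-r_j$. The other factors are holomorphic at $0$ or homogeneous of degree zero. Scaling the small circles to zero, we see that $\sum_j(m_j-r_j)(N-r_j)\le0$. By concavity of $y(1-y)$,
\[ (m-R)N\le\sum_jr_j(m_j-r_j)\le m_1\sum_jm_j\frac{r_j}{m_j}\Bigl(1-\frac{r_j}{m_j}\Bigr)\le\frac{m_1R(m-R)}m. \]
Hence $N\le m_1R/m\le m_1\rho/m$. Equality forces $r_j/m_j=\rho/m$ for all $j$.
\end{proof}

Next we use Howe vectors, as in \cite{CST}. For large $k$ let $\mathcal J_k$ be the group of matrices with
\[ g_{ij}-\mathbf 1_{[i=j]}\in\mathfrak p^{k+(2k+\nu)(i-j)}. \]
It is conjugate to a principal congruence subgroup, and has the character $\psi_k(g)=\psi(\sum g_{i,i+1})$. Let $P$ be the group of matrices with last row $(0,\dots,0,1)$. Let $\kappa_k$ be the function on $P$ which equals $\psi(u)\psi_k(j)$ at $uj\in U(\mathcal J_k\cap P)$, and is zero elsewhere.

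A Whittaker function $\varphi$ transforming by $\psi_k$ restricts to $\varphi(1)\kappa_k$ on $P$. Indeed, if $\varphi(\diag(h,1))\ne0$, then translating by the last column of $U\cap\mathcal J_k$ shows that the last row of $h$ is that of an element of $\mathcal J_k$, and one continues by induction.

Recall that Whittaker functions of an irreducible generic $\pi$ are determined by their restrictions to $P$, and that for tempered $\pi$ the inner product of $L^2(U\backslash P,\psi)$ is $G$-invariant \cite{Be}. Averaging a Whittaker function over $U\cap\mathcal J_k$ against $\psi^{-1}$ preserves its value at $1$, and for large $k$ gives a vector transforming by $\psi_k$. The tempered representations in $\mathfrak s$ form finitely many families, each having constant restriction to any compact open subgroup. So we can fix $k$ such that each of them has a unique Whittaker function $\varphi_\pi$ transforming by $\psi_k$ with $\varphi_\pi(1)=1$.

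\begin{lem}\label{l:packet}
For $a\in A$, the function $\varphi_a(g)=\int a(\pi)\varphi_\pi(g)\,d\mu(\pi)$ lies in the $\mathfrak s$-component of $\mathcal G$, and $\varphi_a=a\cdot\varphi_1$.
\end{lem}

\begin{proof}
The $\varphi_\pi$ all have the same norm. By the Plancherel formula, $f_a(g)=\int a(\pi)\langle\pi(g)\varphi_\pi,\varphi_\pi\rangle\,d\mu$ is, up to a constant, the result of applying $a$ to the $\mathfrak s$-component of the function $\psi_k\in C_c^\infty(G)$. In particular it has compact support.

For $k'\ge k$, the average of $\varphi_\pi$ over $U\cap\mathcal J_{k'}$ restricts to $\kappa_{k'}$ on $P$. Thus, for $k'$ large in terms of $g$ only,
\[ \int_{U\cap\mathcal J_{k'}}\psi^{-1}(u)\langle\pi(ug)\varphi_\pi,\varphi_\pi\rangle\,du=c_{k'}\varphi_\pi(g), \]
with $c_{k'}>0$ independent of $\pi$ and $g$. Hence $\int_U\psi^{-1}(u)f_a(ug)\,du=c_{k'}\varphi_a(g)$ for large $k'$. The case $a=1$, $g=1$ shows that $c_{k'}$ is eventually constant, and the lemma follows.
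\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
Take $\varphi=\varphi_D$. It is supported on $v(\det)=0$, since $D$ and $\mu$ are invariant under unitary unramified twists. We have $\varphi(1)=\CT(\prod H_W)=1$, giving (i). Part (ii) follows from Lemmas~\ref{l:D} and~\ref{l:packet}.

A non-zero element of $C_c^\infty(U_r\backslash\GL_r(F),\psi)$ pairs non-trivially with a $\psi^{-1}$-Whittaker function $\varphi'$ of some irreducible generic $\tau$, see \cite[\S3]{JPSS1}. So suppose that $\int\Phi_{r,z}\varphi'\ne0$. Write $Y=(y,Y')$, with $y$ the first column. We apply the functional equation \cite[Theorem 2.7]{JPSS2} to $\varphi'$ and the translate of $\varphi_\pi$ by $u(y,0)$. After replacing the variable by its inverse transpose times the long Weyl element, it reads
\begin{multline*}
\sum_jc_jq^{-js}\int_{v(\det h)=j}\int\varphi_\pi\left(\begin{pmatrix}0&1\\h&0\end{pmatrix}u(y,Y')\right)\varphi'(h)\,dY'\,dh\\
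=\gamma(s,\pi\times\tau,\psi)\int\kappa_k\bigl(\diag(h,1)u(y,0)\bigr)\varphi'(h)\,dh.
\end{multline*}
This is an identity of Laurent series in $q^s$, and the constants $c_j\ne0$ do not depend on $\pi$. The last integral depends on neither $s$ nor $\pi$. For fixed $j$ and $y$, the integrand on the left is supported in a compact set independent of $\pi$, by \cite[\S2.6]{JPSS2}.

We may therefore multiply by $D(\pi)\omega_\pi(z)$, where $\omega_\pi$ is the central character, and integrate each coefficient over $\pi$ and then over $y$. The coefficients of the $\gamma$-factor lie in $A$, and by homogeneity only one of them contributes. By Lemma~\ref{l:D} we obtain
\begin{equation}\label{e:CT}
\CT\Bigl(\omega_\pi(z)\,\gamma(0,\pi\times\tau,\psi)\prod_WH_W\Bigr)\ne0,
\end{equation}
with the $\gamma$-factor expanded at $t_l=\infty$.

Let $T$ be the semisimplified inertial parameter of $\tau^\vee$, and let $\rho_W$ be the multiplicity of $W$ in $T$. The $\gamma$-factor is multiplicative and depends only on cuspidal supports. The factor for $\sigma_W\otimes t^{v(\det)}$ at $s=0$ is a constant times
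\[ t^{a(W^\vee\otimes T)+r\nu\dim W}\prod_{k=1}^{\rho_W}\frac{1-t/(qb_k)}{1-b_k/t} \]
for certain $b_k\in\C^\times$. Thus \eqref{e:CT} is a constant times a product of the expressions in Lemma~\ref{l:res}, with $\rho=\rho_W$ and
\[ N=\sw(W^\vee\otimes T)+(r+r\nu+v(z))\dim W. \]

Define a rational class $\theta$ of rank $r$ as follows. If $W$ occurs in $V$, put $\theta_{(W,j)}=\alpha_{(W,j)}\rho_W/m_W$. Otherwise put the multiplicity of $W$ in $T$ on the slot $(W,1)$. Lemma~\ref{l:res} says that
\begin{equation}\label{e:bound}
(-v(z)-r\nu)\dim W\ge B(\theta,(W,1))\quad\text{whenever }\rho_W<m_W.
\end{equation}

Put $u=\theta/r-\alpha/n$. If $u\ne0$, Lemma~\ref{l:max} gives a slot $(W,j)$ with $u_{(W,j)}<0$ and $B(u,(W,j))>0$. Then $\rho_W/m_W<r/n$ and $u_{(W,1)}\le u_{(W,j)}$, so also $B(u,(W,1))>0$. By \eqref{e:bound} and Lemma~\ref{l:excess}(i), the inequality in (iii) holds strictly.

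If $u=0$, then \eqref{e:bound} applies to every $W$ in $V$, and again gives the inequality in (iii). Equality there forces equality in Lemma~\ref{l:res} for every $W$, so $\theta=(r/n)\alpha$ is integral. In this case every $\tau$ pairing non-trivially with $\Phi_{r,z}$ has central character $\omega_r^{-1}$ on $\OO^\times$. So $\Phi_{r,z}(\varepsilon h)-\omega_r(\varepsilon)\Phi_{r,z}(h)$ pairs trivially with every $\tau$, and is zero.
\end{proof}

\section{Poincar\'e series}\label{s:poin}

\begin{proof}[Proof of Theorem~\ref{t:weak}]
Let $\alpha$ be the class of $V$. The rational numbers $t$ for which $t\alpha$ is integral and satisfies the determinant condition form a group $h^{-1}\Z$. Then $V=V_0^{\oplus h}$ with $V_0$ minimal, and it suffices to treat $V_0$. So we assume that $h=1$, and by Lemma~\ref{l:rankone} that $n\ge2$.

Choose a non-zero rational differential on $X$, and enlarge $S$ to contain its zeros and poles. Choose $\FF_q$ over which $X$, the differential and the points of $S$ are defined, and such that section~\ref{s:whit} applies to each $V_x$. Let $K$ be the function field over $\FF_q$ and $\A$ its ring of ad\`eles. The differential gives a character $\psi$ of $\A/K$, with $\nu_x=0$ outside $S$ and $\sum\nu_x=2g-2$. We now regard $G=\GL_n$ and $U$ as algebraic groups.

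For $x\in S$ take $\varphi_x$ from Proposition~\ref{p:local}. At the other places let $\varphi_x$ be supported on $U(K_x)G(\OO_x)$ and equal to $1$ on $G(\OO_x)$. This satisfies (i)--(iii) for the trivial representation. Indeed, on the support of the integrand in $\Phi_{r,z}$ the last $r$ rows $(h,hY)$ are integral modulo $U_r$. Thus $v(z)\le0$, and if $v(z)=0$, then $Y$ is integral, which gives the invariance under units.

Put $\varphi=\prod\varphi_x$ and
\[ \mathcal P(g)=\sum_{\gamma\in U(K)\backslash G(K)}\varphi(\gamma g). \]
The sum is locally finite, and $\mathcal P$ has compact support on $G(K)\backslash G(\A)$. We claim that $\mathcal P\ne0$. Writing $U_\gamma=U\cap\gamma^{-1}U\gamma$, the Bruhat decomposition gives
\[ \int_{U(K)\backslash U(\A)}\mathcal P(u)\psi^{-1}(u)\,du=\sum_\gamma\int_{U_\gamma(K)\backslash U(\A)}\varphi(\gamma u)\psi^{-1}(u)\,du, \]
a finite sum over monomial matrices $\gamma$. A term vanishes unless $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U_\gamma(\A)$, that is, unless $\gamma$ is block antidiagonal with scalar blocks.

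A scalar $\gamma$ contributes only if it is a unit everywhere, so lies in $\FF_q^\times$. The determinant condition says that $\prod\omega_x$ is trivial on $\FF_q^\times$, so these terms add up to $q-1$.

Any other such $\gamma$ has the form $\left(\begin{smallmatrix}0&z1_{n-r}\\h&0\end{smallmatrix}\right)$ for a unique $1\le r<n$. Here $U_\gamma=U_h\times U_{n-r}$, where $U_h=U_r\cap h^{-1}U_rh$, and the term equals
\[ \int_{U_h(\A)\backslash U_r(\A)}\psi^{-1}(u)\prod_x\Phi_{x,r,z}(hu)\,du. \]
If it is non-zero, then the product formula and minimality give
\[ 0=-\sum_x\deg(x)v_x(z)\ge r\Bigl(2g-2+\frac1n\sum_xM(V_x)\Bigr)\ge0. \]
So equality holds in (iii) at every place. Then $(r/n)\alpha$ is integral, and by our assumption it fails the determinant condition. Replacing $h$ by $\varepsilon h$ with $\varepsilon\in\FF_q^\times$ multiplies the term by the non-trivial character $\prod_x\omega_{x,r}(\varepsilon)$, so these terms cancel. The total is $q-1$, proving the claim.

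By the spectral decomposition \cite{MW}, $\mathcal P$ pairs non-trivially with a cusp form, or with a unitary Eisenstein series induced from the discrete spectrum. Unfolding, $\varphi$ pairs non-trivially with the Whittaker function of this form. Residual representations of general linear groups are not generic, so the form belongs to a representation $\pi=\pi_1\times\dots\times\pi_k$ induced from unitary cuspidal representations. Each $\pi_x$ is irreducible, unitary and generic, and the local pairing is a homomorphism $\mathcal G\to\pi_x$ which is non-zero on $\varphi_x$. By (ii), its inertial parameter is $\preceq V_x$.

By Lafforgue's theorem \cite{Laf}, an unramified twist of each $\pi_j$ corresponds to a lisse sheaf over $\FF_q$, compatibly with the local correspondence at all places. The direct sum of these sheaves is as required.
\end{proof}

\section{Deformations}\label{s:def}

We need a property of nilpotent orbits, of the same kind as the isotropy of the Steinberg variety. Let $P\subset\GL_n$ be a parabolic subgroup in characteristic zero, with Lie algebra $\mathfrak p$ and Levi quotient $L$. Write $N\mapsto\bar N$ for the projection from $\mathfrak p$ to the Lie algebra of $L$. On a nilpotent orbit, the Kirillov form takes the value $\tr(N[a,a'])$ on the tangent vectors $[a,N]$ and $[a',N]$.

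\begin{lem}\label{l:iso}
Let $O$ and $O_L$ be nilpotent orbits for $\GL_n$ and $L$. On any smooth subvariety of $\{N\in O\cap\mathfrak p:\bar N\in O_L\}$, the Kirillov forms of $O$ and $O_L$ have the same pullback.
\end{lem}

\begin{proof}
Up to sign, the Kirillov form is the exterior derivative of the $1$-form $[a,N]\mapsto\tr(Na)$, so we compare these $1$-forms. Let $\mathfrak q$ be the stabilizer of the flag $(\ker N^j)$. Let $\mathfrak q_L$ be the stabilizer of the flag which this induces for $L$, and let $\mathfrak q'$ be that of $(\ker\bar N^j)$. We may assume that the relative positions of $(\mathfrak p,\mathfrak q)$ and of $(\mathfrak q_L,\mathfrak q')$ are constant.

Consider a tangent vector $[a,N]$, with image $[b,\bar N]$. The first condition gives $a\in a_1+\mathfrak q$ with $a_1\in\mathfrak p$. Then $\mathfrak q_L$ moves by $\bar a_1$, so the second gives $\bar a_1-b\in\mathfrak q_L+\mathfrak q'$. Now $N$ is orthogonal to $\mathfrak q$, and $\bar N$ to $\mathfrak q_L+\mathfrak q'$. Thus $\tr(Na)=\tr(Na_1)=\tr(\bar N\bar a_1)=\tr(\bar Nb)$.
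\end{proof}

\begin{prop}\label{p:def}
Let $V$ be a datum of class $\alpha$, and suppose that some lisse sheaf has datum $\preceq V$. If $V$ is not realizable, then there are realizable data $V^1,\dots,V^r$ with $r\ge2$ and $\bigoplus V^t\preceq V$, whose classes $\beta_t$ satisfy $\sum_t\pp(\beta_t)\ge\pp(\alpha)$.
\end{prop}

\begin{proof}
Let $\Gamma=\pi_1(X^\circ)$. Choose an integral model of the given sheaf over a finite extension of $\Z_\ell$, and let $R$ and $R_x$ be the framed deformation rings of its reduction, for $\Gamma$ and for $I_x$. These groups have $\ell$-cohomological dimension at most one. So $R$ and $R_x$ are power series rings, in $n^2-\chi$ and $n^2$ variables, where $\chi=(2-2g-|S|)n^2-\sum\sw(\End V_x)$. Closed points of their generic fibres are continuous representations, and the tangent spaces there consist of continuous cocycles.

In the generic fibre of the completed tensor product of the $R_x$, the conditions $\preceq V_x$ define a closed subscheme of pure codimension $\sum\dim\End_{I_x}V_x$. This subscheme and the image of $\Spec R[1/\ell]$ both lie in the regular hypersurface on which the pro-$\ell$ parts of the determinants have trivial product. Its inverse image in $\Spec R[1/\ell]$ is non-empty, and any irreducible component $Z$ therefore satisfies
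\begin{equation}\label{e:lower}
\dim Z\ge n^2-\chi-\sum_{x\in S}\dim\End_{I_x}V_x+1=n^2+2\pp(\alpha)-1.
\end{equation}

Give $Z$ its reduced structure, and choose a composition series for the representation at its geometric generic point. Replace $Z$ by a finite \'etale cover of a small regular open subset. We may then assume that this series is defined over $Z$, that its factors are everywhere absolutely irreducible, and that the data of the representation and of the factors are constant. Call these data $V'$ and $V^1,\dots,V^r$, so that $\bigoplus V^t\preceq V'\preceq V$. Let $\alpha'$ be the class of $V'$.

Take a closed point, with sheaf $\F$ and composition factors $\F_t$, and put $e=\dim\End\F$. The tangent space of $Z$ embeds in the space of cocycles. As the data are constant, it maps to $H^1_!(\End\F)$, with image $T$ of dimension at least $\dim Z-n^2+e$. It also maps to $\bigoplus_tH^1_!(\End\F_t)$.

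We claim that the two symplectic forms have the same pullback to this tangent space. After a change of framing the family takes values in a fixed parabolic subgroup $P$, so tangent vectors give cocycles $c,c'$ with values in $\mathfrak p$. If $c|_{I_x}=\partial a_x$, their pairing is the class of
\[ \bigl(\tr(c\cup c'),\ (\tr(a_xc'))_{x\in S}\bigr) \]
in the relative cohomology group $H^2_c(X^\circ,\overline\Q_\ell)$. The same formula applies to the projections $\bar c,\bar c'$, with $\bar c|_{I_x}=\partial b_x$. Since $\tr(c\cup c')=\tr(\bar c\cup\bar c')$, the difference of the pairings comes from the homomorphisms $\tr(a_xc')-\tr(b_x\bar c')\colon I_x\to\overline\Q_\ell$.

These homomorphisms do not change if $c$ or $c'$ is altered by a coboundary from $\mathfrak p$. Write the local representation as $\rho_0(\sigma)\exp(t_\ell(\sigma)N)$, with $\rho_0$ of finite image and $t_\ell$ the $\ell$-adic tame character. Conjugating by $P$, we may assume that $\rho_0$ is constant and commutes with $a_x$ and $b_x$. The homomorphism is then a polynomial in $t_\ell$, hence linear. Up to sign, its linear coefficient is the difference of the Kirillov forms at $N$ and $\bar N$. This vanishes by Lemma~\ref{l:iso}, proving the claim.

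It follows that $T$ has a subspace of codimension at most $\sum_t2\pp(\beta_t)$ which is orthogonal to $T$. By \eqref{e:GOS},
\[ 2\dim T-\sum_t2\pp(\beta_t)\le\dim H^1_!(\End\F)=2\pp(\alpha')-2+2e. \]
Hence $\dim Z\le n^2-1+\pp(\alpha')+\sum\pp(\beta_t)$, and \eqref{e:lower} gives
\[ 2\pp(\alpha)\le\pp(\alpha')+\sum_t\pp(\beta_t). \]
Comparing dimensions of conjugacy classes, $\pp(\alpha')\le\pp(\alpha)$, with equality only if $V'=V$. This gives the required inequality. If $r=1$, then $\beta_1=\alpha'$, so $V'=V$, and $\F$ realizes $V$.
\end{proof}

\section{The exceptional cases}\label{s:exc}

\begin{thm}\label{t:exc}
An exceptional datum is not realizable.
\end{thm}

We use the notation of (a) and (b) in the introduction, and suppose that an irreducible sheaf $\F$ realizes $V$. In case (a) we take $m$ least, so that $m$ divides $h$. We divide the proof into three propositions.

\begin{prop}\label{p:exc1}
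Theorem~\ref{t:exc} holds if $g=1$, or if $E$ is of type $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$.
\end{prop}

\begin{proof}
After a twist $\F$ is tame. By Grothendieck's specialization theorem there is an irreducible complex local system, on a curve of the same genus, with the corresponding local monodromies.

For $g=0$ let $\delta$ be the minimal imaginary root. In case (a) the dimension vector is the sum of $h/m$ copies of $m\delta$. In case (b), listing last the eigenvalue which has been changed, it is the sum of $h$ copies of $\delta$ and a simple root, and $\pp=h$. In both cases all the summands satisfy the determinant condition, and the sum of their values of $\pp$ is at least that of the total. This contradicts \cite[Theorem 1.1]{CBH}.

For $g=1$ we can twist so that there is only one singular point. We obtain an irreducible pair of matrices $A_1,A_2$ of size $h$. In case (a) their commutator is a scalar of order $m$. Then $A_1^m$ and $A_2^m$ are scalar, which forces $h\le m$. In case (b) it is a transvection. Then $A_1A_2-A_2A_1$ has rank one, so there is a common eigenvector \cite{Gu}.
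\end{proof}

From now on $g=0$ and $E$ has rank two. Characters of $I_x$ have square roots, since $H^2(I_x,\Z/2)=0$. So, by Lemma~\ref{l:rankone}, we may twist to make $\det E_x=1$ for all $x$, at the cost of one extra point $y$ where $V_y$ is a tame scalar $\eta$. The order of $\eta^2$ is $m$ in case (a). In case (b) we have $\eta^2=1$, and we absorb $\eta$ into $E$.

\begin{prop}
Theorem~\ref{t:exc} holds in case (b) for $E$ of rank two.
\end{prop}

\begin{proof}
We have
\[ \Lambda^2(E_x^{\oplus h})=(\Sym^2E_x)^{\oplus\binom h2}\oplus1^{\oplus\binom{h+1}2}, \]
and $a(\Sym^2E_x)=a(\End E_x)$. So for the datum $E^{\oplus h}$, the Euler characteristic of the middle extension of the exterior square would be $2h(2h-1)-8\binom h2=2h$.

At the point where $V$ differs from $E^{\oplus h}$, there are three possibilities for $V_x$:
\begin{gather*}
L\otimes(J_2\oplus J_1^{h-2})\oplus(L^{-1})^{\oplus h}\quad(L^2\ne1),\qquad W\otimes(J_2\oplus J_1^{h-2})\quad(\dim W=2),\\
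L\otimes(J_3\oplus J_1\oplus J_2^{h-2})\quad(L^2=1).
\end{gather*}
In each case the Swan conductor of $\Lambda^2V_x$ is unchanged, and the dimension of its invariants drops by $h$. In the first and third cases it goes from $h^2$ to $h^2-h$. In the second the invariants are those of $\Sym^2(J_2\oplus J_1^{h-2})$, on which the logarithm of monodromy has rank $h$.

Thus the middle extension of $\Lambda^2\F$ has Euler characteristic $h>0$, so has non-zero $H^0$ or $H^2$. As $\F$ is irreducible, it is symplectic. But $V_x$ is not symplectic. In the first case it is not self-dual, and in the other two an orthogonal block, $W\otimes J_2$ or $L\otimes J_3$, has multiplicity one.
\end{proof}

For the last case we lift to characteristic zero. A finite group is a \emph{local Oort group} if every extension of $\overline\FF_p[[t]]$ with that Galois group lifts. The following are local Oort groups: cyclic groups (Obus--Wewers, Pop), the dihedral groups $D_p$ of order $2p$ (Bouw--Wewers, Pagot), $A_4$ and $D_9$ (Obus), $D_4$ (Weaver), and $D_{25}$. The last is the main theorem of \cite{Da}, whose introduction gives references for the others. It also recalls the local--global principle of Garuti, Green--Matignon and Bertin--M\'ezard, by which any choice of local lifts of a Galois cover of curves extends to a global lift.

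\begin{prop}
Theorem~\ref{t:exc} holds in case (a) for $E$ of rank two.
\end{prop}

\begin{proof}
Let $H$ be the monodromy group of $\F$ modulo $\pm1$. At a point $x$ where this is wildly ramified, the inertia group $G_x$ is a finite subgroup of $\SL_2/\{\pm1\}$, with a normal Sylow $p$-subgroup and cyclic quotient.

We check that $G_x$ is a local Oort group. If it is not cyclic, then $E_x$ is irreducible and $\sw(\End E_x)\le5$. Either $p=2$ and $G_x=A_4$, or $G_x=D_k$ with $k$ a power of $p$. In the dihedral case, $\End E_x$ is the sum of $1$, a quadratic character $\chi$, and the representation induced from a character $\theta$ of order $k$ of $\ker\chi$. Hence $\sw(\End E_x)=2\sw(\chi)+\sw(\theta)$, and $\sw(\theta)\ge k/p$. For $p$ odd this leaves $k=p,9,25$. For $p=2$ we have $\sw(\chi)\ge1$, leaving $k=2,4$.

Fix a lift of each of these local extensions. The Artin character of a local extension is the sum of the Artin characters at the branch points of its lift, by the Riemann--Hurwitz formula for all the quotients \cite{Ber}. Each non-trivial element of $\SL_2/\{\pm1\}$ has a fixed space of codimension two on $\End E_x$. So the lift has $a(\End E_x)/2$ branch points. The same count is correct at the tame points. Thus, apart from $y$, there are four branch points in all.

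Apply the local--global principle to the finite quotients of $H$, always with the same local lifts. By compactness we obtain topological generators of $H$ with product one, lying in the conjugacy classes given by the five branch points. Lift them to $\GL_{2h}$. We get an irreducible tuple of four matrices, conjugate to $A_j^{\oplus h}$ with $A_j\in\SL_2$ non-scalar, whose product is a scalar with square of order $m$. The dimension vector is $h\delta$ for $\tilde D_4$, and $m\delta$ satisfies the determinant condition. As $m<h$, this contradicts \cite[Theorem 1.1]{CBH}.
\end{proof}

\section{The Deligne--Simpson Problem}\label{s:main}

In this section $V$ is a minimal datum, of rank $n\geq2$ and class $\alpha$. It remains to show that the decompositions in Proposition~\ref{p:def} occur only for exceptional data. The first step resembles Saint-Donat's analysis of linear systems on K3 surfaces \cite{SD}.

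\begin{lem}\label{l:delta}
Let $V^1,\dots,V^r$ be as in Proposition~\ref{p:def}. Then $\Delta(\alpha,\alpha)$ is even, and one of their classes $\delta$ satisfies $\Delta(\delta,\delta)=0$ and $\Delta(\alpha,\delta)\in\{0,1\}$.
\end{lem}

\begin{proof}
The difference $\alpha-\sum\beta_t$ is a sum of elements of the form $(W,j+1)-(W,j)$, each supported at one point. Such an element has square $-2$, and pairs non-negatively with the class of any datum. In particular $\Delta(\alpha,\alpha)$ is even.

By \eqref{e:nef} we have $\pp(\alpha)\ge1$. So we may number the classes such that $\pp(\beta_t)\ge1$ just for $1\le t\le k$, where $k\ge1$. Put $\beta=\beta_1+\dots+\beta_k$ and $\gamma=\alpha-\beta$. Then $\Delta(\gamma,\alpha)\ge0$ by \eqref{e:nef}, and $\Delta(\gamma,\beta_t)\ge0$ for $t\le k$ by \eqref{e:GOS}. Also $\Delta(\beta_t,\beta_{t'})\ge0$ for $t,t'\le k$ by Lemma~\ref{l:hodge}. The inequality $\sum\pp(\beta_t)\ge\pp(\alpha)$ becomes
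\begin{equation}\label{e:conn}
2\sum_{t<t'\le k}\Delta(\beta_t,\beta_{t'})+\Delta(\gamma,\beta)+\Delta(\gamma,\alpha)\le2k-2.
\end{equation}

If $\Delta(\beta_t,\beta_t)=0$ for all $t\le k$, this gives $\sum_{t\le k}\Delta(\alpha,\beta_t)\le2k-2$, and we are done. So suppose that $\Delta(\beta_1,\beta_1)\ge2$. Then $\Delta(\beta_1,\beta_t)\ge1$ for $2\le t\le k$. Hence equality holds for each such $t$, and all other terms of \eqref{e:conn} vanish. If $k\ge2$, then $\Delta(\alpha,\beta_2)=1$, and $\Delta(\beta_2,\beta_2)=0$ by Lemma~\ref{l:hodge}. If $k=1$, then $\gamma$ has positive rank and $\Delta(\gamma,\gamma)=\Delta(\gamma,\beta_1)=0$, contrary to that lemma.
\end{proof}

For $g=0$ we say that a class has \emph{affine shape} if its square is zero and, at each point, it is a positive multiple of one of the following:
\begin{itemize}
\item[(1)] a slot $i$ of rank two with $B(i,i)\in\{4,6,8\}$;
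\item[(2)] a sum of two non-parallel slots of rank one;
\item[(3)] a sum of $w\ge1$ distinct parallel slots of rank one.
\end{itemize}
For such a class $\beta$, the numbers $B(\beta_x,\beta_x)/(\rank\beta)^2$ add up to $2$. In types (1) and (2) they are half-integers $\ge1$, and in type (3) they equal $1-1/w$. So if (1) or (2) occurs, then every $w$ is at most $2$. Otherwise the $w>1$ are $(2,2,2,2)$, $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$. Thus a datum of affine shape is a direct sum of copies of a basic datum.

\begin{prop}\label{p:shape}
Suppose $g=0$. Let $\delta\neq0$ have non-negative integer coefficients, involve only slots of $\alpha$, and satisfy $\Delta(\delta,\delta)=0$.

(i) If $\delta=\alpha$, then $\alpha$ has affine shape.

(ii) If $\rank\delta<n$, $\Delta(\alpha,\delta)=1$ and $\Delta(\alpha,\alpha)\ge2$, then $\delta$ has affine shape and $\alpha=h\delta+i_1-i_0$ for an integer $h\ge2$. Here $i_0$ and $i_1$ are parallel slots at one point, with coefficients $1$ and $0$ in $\delta$.
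\end{prop}

\begin{proof}
Put $\nu=\rank\delta$ and $M_x=M(V_x)$. We have $\nu\ge2$, since an effective class of rank one has square $-2$. By \eqref{e:nef}, $\sum M_x=2n$ and all slots of $\delta$ have $\epsilon=0$, except that in (ii) there is one slot $i_0$, at a point $x_0$, with coefficient $1$ in $\delta$ and $\epsilon(i_0)=1$. Define
\[ \eta_x=M_x-nB(\delta_x,\delta_x)/\nu^2,\qquad\text{so that}\quad\sum_x\eta_x=0. \]

\emph{The points other than $x_0$.} If $\delta_x$ involves a slot of rank at least two, then $\alpha_x$ and $\delta_x$ are of type (1) and $\eta_x=0$, by Lemma~\ref{l:excess}(iii).

If $\delta_x$ involves non-parallel slots $i,i'$ of rank one, then Lemma~\ref{l:excess}(ii) gives
\[ \alpha_i\ge n(i)\ge\alpha_{i'}\ge n(i')\ge\alpha_i. \]
It follows that $\alpha_x=(n/2)(i+i')$. Hence $\eta_x\ge0$, with equality only if $\delta_x$ is proportional to $\alpha_x$.

Otherwise $\delta_x$ involves $w$ parallel slots of rank one, and these have a common coefficient $m$ in $\alpha$. Twist to make them tame, and put $y_x=n-wm$. Then $M_x=n-m+\sw(V_x)$, so
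\begin{equation}\label{e:eta}
\eta_x\ge y_x/w+\sw(V_x),
\end{equation}
with equality if and only if the coefficients of $\delta_x$ are equal.

In all three cases $\eta_x\ge0$, and if $\eta_x=0$, then $\alpha_x=(n/\nu)\delta_x$ is of type (1), (2) or (3). This proves (i). It also shows the following.

$(*)$ If $\nu=2$, and some $x\ne x_0$ has $\eta_x=0$ and $B(\delta_x,\delta_x)>0$, then $n$ is even.

\emph{The case when $i_0$ has rank at least two.} By Lemma~\ref{l:excess}(iii), $\alpha_{x_0}=ki_0+i'$. The slot $i'$ is not in $\delta$, for otherwise $\epsilon(i')=0$, which forces $i'$ to have rank one and $n=3\le\nu$. So $\delta_{x_0}=i_0$, $\nu=2$ and $\eta_{x_0}=0$. Hence all $\eta_x$ vanish. If $i'$ had rank one, then $n$ would be odd and $B(i_0,i_0)=4$, contrary to $(*)$. Thus $i'$ is parallel to $i_0$, as required.

\emph{The case when $i_0$ has rank one.} Then all slots of $\delta_{x_0}$ have rank one, by Lemma~\ref{l:excess}(iii). We show first that we may assume:

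$(**)$ At each point, $B(\delta_x,i)$ is the same for all slots $i$ of $\delta_x$.

For this purpose we replace any slot of type (1), in both $\alpha$ and $\delta$, by a sum of two rank one slots with the same square. This does not change the pairings between $\alpha$ and $\delta$. A choice of one slot of $\delta$ at each point now gives a class $\lambda$ of rank one, with $\Delta(\lambda,\lambda)=-2$ and $\Delta(\alpha,\lambda)\ge0$. The class $\delta/\nu$ is a weighted average of all these. So either $\Delta(\delta,\lambda)=0$ for all $\lambda$, giving $(**)$, or $\Delta(\delta,\lambda)=-k<0$ for some $\lambda$.

In the latter case $\delta'=\delta-k\lambda$ has square zero and $\Delta(\delta,\delta')=k^2$. By Lemmas~\ref{l:max} and~\ref{l:hodge}, it has positive rank and $\Delta(\alpha,\delta')>0$. So $\Delta(\alpha,\delta')=1$. Applying Lemma~\ref{l:hodge} to $\alpha$ and $\delta+\delta'$ gives $k=1$ and $\alpha=\delta+\delta'$. Thus $n=2\nu-1$ is odd, and no slot of type (1) was present. Now $\delta'$ satisfies the hypotheses of (ii), and $n\ne2\rank\delta'-1$, so this alternative does not arise for $\delta'$. The rest of the proof then shows that $\rank\delta'$ divides $n=2\rank\delta'+1$, which is absurd as $\rank\delta'\ge2$.

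We now assume $(**)$, so equality holds in \eqref{e:eta}. The slots of $\delta_{x_0}$ other than $i_0$ are mutually parallel, since otherwise, as above, two of them would exhaust $\alpha_{x_0}$. Let $m$ be their common coefficient in $\alpha$, and let $i$ be one of them.

Suppose that $i_0$ is parallel to $i$. Then $\alpha_{i_0}=m-1$, and by $(**)$, $\delta_{x_0}$ is a sum of $\nu$ distinct slots. Twisting and writing $n=\nu m-1+y$, we get
\[ \eta_{x_0}=(y-1)/\nu+\sw(V_{x_0}). \]
If $y\ge1$, then all $\eta_x$ vanish, $y=1$ and $\sw(V_{x_0})=0$, which is the assertion. If $y=0$, then by \eqref{e:eta} just one other point has $\eta_x\ne0$, and it has $w=\nu$ and $y_x=1$. Then $n\equiv-1\equiv1$ modulo $\nu$, so $\nu=2$ and $n$ is odd. These two points contribute only $4$ to $\sum B(\delta_x,\delta_x)=8$, contrary to $(*)$.

Finally suppose that $i_0$ is not parallel to $i$, and let $s\ge1$ be the slope of their ratio. If $\delta_{x_0}$ involves $w$ slots, Lemma~\ref{l:excess}(ii) gives
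\[ m\ge n(i)\ge\alpha_{i_0},\qquad\alpha_{i_0}+1\ge n(i_0)\ge(w-1)m. \]
If $w\ge3$, this forces $n=3\le\nu$. So $w=2$, and by $(**)$ we have $\delta_{x_0}=i+i_0$ and $\nu=2$. Write
\[ 2M_{x_0}+1=B(\alpha_{x_0},i+i_0)=(1+s)n+c. \]
Each further slot $i'$ of $\alpha_{x_0}$ contributes at least $d_{i'}\alpha_{i'}$ to $c$, and $\eta_{x_0}=(c-1)/2$. We cannot have $c=0$, since then $1=\epsilon(i_0)-\epsilon(i)$ would be divisible by $1+s$. Hence $c=1$, all $\eta_x$ vanish, and there is just one further slot $i_1$, parallel to $i$ or to $i_0$. If it is parallel to $i$, then $1=(1+s)(m+1-\alpha_{i_0})-1$. This gives $s=1$ and $n=2m+1$, contrary to $(*)$. So it is parallel to $i_0$, and $1=(1+s)(m-\alpha_{i_0}-1)+1$. Thus $\alpha_{x_0}=m\delta_{x_0}+i_1-i_0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The conditions are necessary by Lemma~\ref{l:rankone} and Theorem~\ref{t:exc}. Conversely, suppose that $V$ satisfies the determinant condition and is not realizable. By Theorem~\ref{t:weak}, Proposition~\ref{p:def} and Lemma~\ref{l:delta}, there is a realizable datum $E'$ of rank less than $n$, whose class $\delta$ satisfies $\Delta(\delta,\delta)=0$ and $\Delta(\alpha,\delta)\in\{0,1\}$. It is a summand of a datum $\preceq V$, so $\delta$ involves only slots of $\alpha$. Also $E'$ satisfies the determinant condition.

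The equation $\Delta(\delta,\delta)=0$ is impossible for $g\ge2$. For $g=1$ it says that each $\delta_x$ is a multiple of a single slot of rank one.

If $\Delta(\alpha,\delta)=0$, then $\alpha$ and $\delta$ are proportional by Lemma~\ref{l:hodge}. By Proposition~\ref{p:shape}(i), or directly if $g=1$, both $V$ and $E'$ are sums of copies of one basic datum. So $V$ is exceptional of type (a).

Suppose that $\Delta(\alpha,\delta)=1$. Then $\Delta(\alpha,\alpha)\ne0$ by \eqref{e:nef}, so $\Delta(\alpha,\alpha)\ge2$. If $g=0$, Proposition~\ref{p:shape}(ii) shows that $E'$ is basic and $\alpha=h\delta+i_1-i_0$. If $g=1$, then $E'$ has rank one and $\sum a(V_x\otimes {E'_x}^{-1})=1$, which gives the same conclusion.

Let $W$ and $W\otimes\chi$ be the representations in $i_0$ and $i_1$, with $\chi$ tame. The determinant conditions for $V$ and $E'$ give $\chi^{\dim W}=1$. This implies $W\otimes\chi\cong W$. For if $\chi\ne1$, then $\dim W=2$ and $p$ is odd, so $W$ is induced from the unique subgroup of index two, which is $\ker\chi$. The slots of $\delta$ at this point all have coefficient one, so $W$ occurs in a single block $W\otimes J_k$ of $E'$. Since the coefficients $\alpha_{(W,j)}$ are non-increasing in $j$, we have $i_0=(W,k)$ and $i_1=(W,k+1)$. Thus $V$ is exceptional of type (b).
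\end{proof}

Together with Lemma~\ref{l:rankone} and Proposition~\ref{p:reduce}, this decides whether any given datum is realizable.

\end{document}
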